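\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\co}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\SO}{\mathit{SO}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\KO}{\mathit{KO}}
\newcommand{\cs}{\mathit{cs}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\hol}{\operatorname{Hol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Galois conjugation and instanton Floer homology]
{Galois conjugation and the rigidity of instanton Floer homology under homology cobordism}
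\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57R58, 57Q60, Secondary 57K31, 14P25}
\keywords{Homology cobordism group, instanton Floer homology, Galois conjugation, Casson invariant, Brieskorn sphere}

\begin{abstract}
The leading term of the map that a homology cobordism induces on filtered instanton Floer complexes counts flat $\SU(2)$-connections. We prove that, modulo $2$, this count is determined by the fundamental groups and is invariant under Galois conjugation. As an application, we give a criterion for the entire instanton Floer homology of a homology $3$-sphere to survive in every homology cobordant manifold. For example, if $6n-1$ is prime, then the instanton homology of $\Sigma(2,3,6n-1)$, which has rank $2n$, injects into that of every homology sphere in its homology cobordism class. Among homology spheres satisfying the criterion, the Casson invariant is a homology cobordism invariant. We also show that the Brieskorn spheres with positive Fintushel-Stern invariant nearly minimize the rank of instanton homology in their classes.
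\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most of what is known about the homology cobordism group $\Theta^3_\z$ comes from gauge theory and Floer theory. Fintushel-Stern \cite{FS90} and Furuta \cite{Fu90} found a subgroup $\z^\infty$, Fr{\o}yshov \cite{Fr02} constructed a homomorphism $h\colon\Theta^3_\z\to\z$, and Dai-Hom-Stoffregen-Truong \cite{DHST23} found a summand $\z^\infty$. Daemi \cite{Da20} and Nozaki-Sato-Taniguchi \cite{NST24} obtained real-valued invariants $\Gamma_Y(k)$ and $r_s(Y)$ from the Chern-Simons filtration.

Floer homology itself is not a homology cobordism invariant, and it is a basic problem to decide how much of it is. The Floer-theoretic invariants above rest on one principle: a homology cobordism preserves the reducible solution, and hence the part of the Floer complex which is tied to it. In Seiberg-Witten and Heegaard Floer theory, this part is measured by the connected homologies of Stoffregen \cite{St20} and Hendricks-Hom-Lidman \cite{HHL21}. It can be very small. For $\Sigma(2,3,6n-1)$, the connected Heegaard Floer homology has rank at most $1$ and $h$ accounts for a subgroup of rank $2$, while the instanton homology $I_*$ has rank $2n$. The whole of $I_*$ is known to inject under \emph{ribbon} homology cobordisms, those without $3$-handles, by work of Daemi-Lidman-Vela-Vick-Wong \cite{DLVW22}.

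In this paper, we establish a second principle, which is arithmetic: if a generator of the instanton complex survives a homology cobordism, then so do its unitary Galois conjugates. For many homology spheres, this forces all of $I_*$ to survive, with no hypothesis on the cobordism.

\subsection{The Galois symmetry}
Let $R^*(Y)$ be the set of conjugacy classes of irreducible representations $\alpha\colon\pi_1(Y)\to\SU(2)$ of a homology sphere $Y$. We call $\alpha$ \emph{non-degenerate} if $H^1(Y;\ad\alpha)=0$, and we call $Y$ non-degenerate if every $\alpha\in R^*(Y)$ is. Applying a field automorphism $\sigma\in\Aut(\co)$ to matrix entries gives a representation $\alpha^\sigma\colon\pi_1(Y)\to\SL(2,\co)$, a \emph{Galois conjugate} of $\alpha$. We call $\alpha^\sigma$ \emph{unitary} if it can be conjugated into $\SU(2)$. It then defines an element of $R^*(Y)$, which is non-degenerate if $\alpha$ is. Its Chern-Simons value and its Floer index usually differ from those of $\alpha$.

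Let $W$ be a homology cobordism from $Y$ to $Y'$, and let $\alpha\in R^*(Y)$ and $\beta\in R^*(Y')$ be non-degenerate. The flat connections on $W$ which join $\alpha$ to $\beta$ form a compact space, possibly singular and of positive dimension. Perturbing the anti-self-duality equation gives a count
\[
n_W(\alpha,\beta)\in\F_2;
\]
see Definition~\ref{def:count}. These counts form the leading term of the cobordism map with respect to the Chern-Simons filtration. The following is our main theorem.

\begin{thm}\label{main}
Let $W$, $\alpha$ and $\beta$ be as above.
\begin{enumerate}
\item The count $n_W(\alpha,\beta)$ depends only on $\alpha$, $\beta$ and the homomorphisms
$\pi_1(Y)\to\pi_1(W)\leftarrow\pi_1(Y')$.
\item Suppose that $n_W(\alpha,\beta)=1$. Let $\sigma\in\Aut(\co)$ be such that $\alpha^\sigma$ is unitary and $\beta^\sigma$ has real character. Then $\beta^\sigma$ is unitary and $n_W(\alpha^\sigma,\beta^\sigma)=1$.
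\end{enumerate}
In particular, $n_W(\alpha^\sigma,\beta^\sigma)=n_W(\alpha,\beta)$ whenever $\alpha^\sigma$ and $\beta^\sigma$ are unitary.
\end{thm}

The closest earlier work is due to Mares-Nozaki-Taniguchi \cite{MNT26}. By \cite{Da20,NST24}, some representation realizing a finite value of $r_s$ extends over any given homology cobordism; see also \cite{Tan22}. In \cite{MNT26}, it is observed that its Galois conjugates then extend as well, and their volumes are used to prove that graph manifolds do not generate $\Theta^3_\z$. We owe the use of Galois conjugation to that paper. The existence of an extension has no consequence for Floer homology, however, since extensions can cancel in pairs or have the wrong index. Theorem~\ref{main} rules out both possibilities.

The difficulty is that the self-dual part of the curvature is not an algebraic object. We show that its size is nevertheless comparable to that of the algebraic equations for a representation, and that the index bundle of the anti-self-duality operator on a homology cobordism has trivial Stiefel-Whitney classes. These two facts identify $n_W$ with a Segre number of a scheme over a number field (Theorem~\ref{formula}). The argument was suggested by Siebert's formula for virtual classes \cite{Si04} and by the theory of isotropic sections of Borisov-Joyce \cite{BJ17} and Oh-Thomas \cite{OT23}, although we use none of their results.

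\subsection{Topological applications}
Following \cite{NST24}, let $\Theta^3_{\z,\infty}$ be the subgroup of classes with $r_0(Y)=r_0(-Y)=\infty$. A class lies outside this subgroup if $h(Y)\neq0$, or if $Y$ is a Seifert homology sphere whose Fintushel-Stern invariant $R$ is positive \cite[Corollaries 1.3 and 1.4]{NST24}. We write $\z_{(2)}$ for the ring of rational numbers with odd denominator.

\subsubsection{Rigidity of instanton homology}

\begin{thm}\label{rigid}
Let $Y$ be a non-degenerate homology sphere with $[Y]\notin\Theta^3_{\z,\infty}$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] The elements of $R^*(Y)$ are Galois conjugate to one another, and their Chern-Simons values in $\R/\z$ are distinct.
\item[(b)] $Y$ is hyperbolic, and every element of $R^*(Y)$ is Galois conjugate to the lift of the holonomy representation.
\end{enumerate}
Then every homology cobordism from $Y$ to itself induces an automorphism of $I_*(Y;\z_{(2)})$. Moreover, every homology cobordism from $Y$ to any homology sphere $Y'$ induces a split injection
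\[
I_*(Y;\z_{(2)})\longrightarrow I_*(Y';\z_{(2)})
\]
of $\z/8$-graded groups.
\end{thm}

Thus, as far as instanton homology can tell, $Y$ lies below every member of its class in the ribbon order. Compare Gordon's question \cite{Go81} whether a knot concordance class has a unique minimal element. The Casson invariant $\lambda$ does not descend to $\Theta^3_\z$, but we obtain the following.

\begin{cor}\label{casson}
If two homology spheres satisfying the hypotheses of Theorem~\ref{rigid} are homology cobordant, then they have isomorphic instanton homology over $\z_{(2)}$ and the same Casson invariant.
\end{cor}

\subsubsection{Brieskorn spheres}

\begin{thm}\label{prime}
Let $q$ and $r$ be distinct odd primes. Suppose that $\Sigma=\Sigma(2,q,r)$ has $R(2,q,r)>0$ or $h(\Sigma)\ne0$. Then every homology cobordism from $\Sigma$ to a homology sphere $Y'$ induces an injection $I_*(\Sigma;\z)\to I_*(Y';\z)$, which splits over $\z_{(2)}$.
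\end{thm}

Since $R(p,q,pqn-1)=1$, Dirichlet's theorem gives infinitely many examples for each odd prime $q$. The simplest are the following.

\begin{cor}\label{furuta}
If $6n-1$ is prime, then the least rank of $I_*(Y')$ among all $Y'$ homology cobordant to $\Sigma(2,3,6n-1)$ is exactly $2n$.
\end{cor}

The rank of $I_*(\Sigma(a_1,a_2,a_3))$ is less than $a_1a_2a_3$. Hence the next theorem, which makes no primality assumption, has the best possible exponent.

\begin{thm}\label{allB}
Let $\varepsilon>0$. For all but finitely many Brieskorn spheres $\Sigma(a_1,a_2,a_3)$ with $R(a_1,a_2,a_3)>0$, every homology sphere $Y'$ homology cobordant to $\Sigma(a_1,a_2,a_3)$ satisfies
\[
\rank I_*(Y')\geq(a_1a_2a_3)^{1-\varepsilon}.
\]
\end{thm}

\subsection{A hyperbolic $3$-manifold}
The method also gives information when $R^*(Y)$ meets several Galois orbits. We illustrate this on the hyperbolic manifold studied in \cite{NST24,MNT26}, relying on the computer calculations in those papers.

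\begin{prop}\label{hyp}
Every homology sphere $Y'$ homology cobordant to $S^3_{1/2}(5_2^*)$ satisfies $\rank I_*(Y')\geq4$.
\end{prop}

Our results for hyperbolic manifolds are less complete than those for Brieskorn spheres. The manifold $S^3_{1/2}(5_2^*)$ itself has rank $8$, and we have not verified condition (b) of Theorem~\ref{rigid} in any example. We also do not settle the conjecture of \cite{NST24} that $r_s(S^3_{1/2}(5_2^*))$ is irrational.

\subsection*{Organization}
Section~\ref{sec:review} recalls the filtered instanton complex and relates $n_W$ to the cobordism map. In Section~\ref{sec:galois}, we give an algebraic formula for $n_W$ and deduce Theorem~\ref{main}. Section~\ref{sec:app} contains the proofs of the applications.

\section{Review of the filtered cobordism map}\label{sec:review}

We work with smooth oriented manifolds. A homology cobordism from $Y$ to $Y'$ is an integral one, with $\partial W=Y\amalg-Y'$. Our references for instanton homology are \cite{Do02} and \cite[Section 2]{NST24}, and we use the conventions of the latter.

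\subsection{Counting flat connections}
Let $W$, $\alpha$ and $\beta$ be as in Theorem~\ref{main}, and let $W^*$ be $W$ with cylindrical ends attached. Fix $k\geq4$ and a small exponential weight $\delta>0$. Let $\B$ be the space of gauge equivalence classes of $L^2_{k,\delta}$ connections $A$ on $W^*$ which are asymptotic to $\alpha$ and $\beta$ and satisfy
\begin{equation}\label{energy}
\int_{W^*}\operatorname{Tr}(F_A\wedge F_A)=0 .
\end{equation}
It is empty unless $\cs(\alpha)=\cs(\beta)$ in $\R/\z$. Since the limits are irreducible and non-degenerate, $\B$ is a Hilbert manifold, and $A\mapsto F_A^+$ is a Fredholm section of the bundle $\mathcal E$ of $L^2_{k-1,\delta}$ self-dual forms. Let $d$ be its index.

By \eqref{energy}, the zeros of this section are the flat connections. Holonomy identifies them with the compact space
\begin{equation}\label{ZR}
\{\rho\colon\pi_1(W)\to\SU(2)\mid \rho|_{\pi_1(Y)}=\alpha,\ \rho|_{\pi_1(Y')}\text{ is conjugate to }\beta\},
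\end{equation}
where a homomorphism representing $\alpha$ has been fixed.

\begin{defn}\label{def:count}
If $\B\neq\emptyset$ and $d=0$, let $n_W(\alpha,\beta)\in\F_2$ be the mod $2$ degree of $F^+$, that is, the number of zeros near \eqref{ZR} of a small generic perturbation. Otherwise put $n_W(\alpha,\beta)=0$.
\end{defn}

If we regard $W$ as a cobordism from $-Y'$ to $-Y$, the equation is unchanged. Hence Theorem~\ref{main}(2) will also hold with the roles of $\alpha$ and $\beta$ exchanged.

\begin{lem}\label{reverse}
If \eqref{ZR} is non-empty, then reversing the orientation of $W$ replaces $d$ by $-d$.
\end{lem}

\begin{proof}
Let $\rho$ be a point of \eqref{ZR} and put $b^i=\dim H^i(W;\ad\rho)$. The local system is acyclic on $\partial W$, so $b^0=b^4=0$, $b^1=b^3$ and $b^2=b^++b^-$. The two indices are $b^1-b^+$ and $b^1-b^-$. Their sum is $-3\chi(W)=0$.
\end{proof}

\subsection{The leading term}
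Let $Y$ be non-degenerate. Then the Floer complex can be defined with an arbitrarily small perturbation which vanishes near the flat connections. The $\z$-graded complex $CI_*(Y)$ is generated by the lifts of the elements of $R^*(Y)$. A lift has an index in $\z$ and a value $\cs\in\R$, and consecutive lifts differ by $(8,1)$. The $\z/8$-graded complex $C_*(Y)$, whose homology is $I_*(Y)$, has the basis $R^*(Y)$; as a group we identify it with $\bigoplus_{i=0}^7CI_i(Y)$.

The differential strictly decreases $\cs$. A homology cobordism $X$ from $Y$ to itself induces a chain map $f_X$ which preserves the index and, for small perturbations, does not increase $\cs$. On homology, cobordism maps are functorial.

For a regular value $r>0$, let $CI^{[0,r]}_*(Y)$ be the subquotient generated by the lifts with $0\leq\cs<r$. Counting trajectories to the trivial connection gives a class $[\theta^{[0,r]}]$ in its first rational cohomology. By \cite[Sections 2.5 and 3.1]{NST24}, these classes are compatible with restriction and satisfy
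\begin{equation}\label{theta}
f_X^*[\theta^{[0,r]}]=[\theta^{[0,r]}].
\end{equation}
The invariant $r_0(Y)\in(0,\infty]$ is characterized by the property that $[\theta^{[0,r]}]$ is zero for $r<r_0(Y)$ and non-zero for $r>r_0(Y)$.

Let $N_X$ be the matrix $(n_X(\alpha,\beta))_{\alpha,\beta\in R^*(Y)}$. It is block diagonal, with one block for each Chern-Simons value in $\R/\z$.

\begin{prop}\label{leading}
Let $X$ be a homology cobordism from a non-degenerate homology sphere $Y$ to itself.
\begin{enumerate}
\item The characteristic polynomial of $f_X$ on $C_*(Y)$ reduces modulo $2$ to that of $N_X$.
\item If $r_0(Y)<\infty$, then the block of $N_X$ with Chern-Simons value $r_0(Y)$ has $1$ as an eigenvalue.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a$ and $b$ be lifts of $\alpha$ and $\beta$ with $\cs(a)=\cs(b)$. The connections from $a$ to $b$ are those satisfying \eqref{energy}, and $d=\ind(a)-\ind(b)$. As the perturbations tend to zero, so does the $L^2$-norm of the curvature of perturbed solutions. There is then no bubbling or breaking, so the solutions approach \eqref{ZR} in $\B$. Hence the coefficient of $b$ in $f_X(a)$ is $n_X(\alpha,\beta)$ modulo $2$. Ordering the generators of each index by $\cs$ makes $f_X$ block triangular, and (1) follows.

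For (2), take regular values $r_-<r_0(Y)<r_+$ close to $r_0(Y)$, and put $C^\pm=CI_*^{[0,r_\pm]}(Y)\otimes\q$. By \eqref{theta}, $\theta$ is a non-zero $f_X$-invariant functional on $H_1(C^+)$. It vanishes on the image of $H_1(C^-)$, so it descends to the image of $H_1(C^+)$ in $H_1(C^+/C^-)$. Therefore $f_X$ has the eigenvalue $1$ on $C^+/C^-$. On this quotient, $f_X$ is given by an integer matrix which reduces to the block in question.
\end{proof}

\begin{cor}\label{rank}
Let $Y$ be non-degenerate, and suppose that all elements of $R^*(Y)$ have Floer indices of the same parity. Let $W$ be a homology cobordism from $Y$ to $Y'$, and put $X=W\cup_{Y'}-W$. Then $\rank I_*(Y')$ is at least the number of non-zero eigenvalues of $N_X$, counted with multiplicity.
\end{cor}

\begin{proof}
Here $I_*(Y)=C_*(Y)$, and $f_X$ factors through $I_*(Y')$. Apply Proposition~\ref{leading}(1).
\end{proof}

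\section{The Galois symmetry}\label{sec:galois}

We fix $W$, $\alpha$ and $\beta$ as in Theorem~\ref{main}, and view $\SU(2)$ as the unit sphere in the quaternions $\mathbb H$.

\subsection{An algebraic formula}
By non-degeneracy, the characters of $\alpha$ and $\beta$ are isolated points of the $\SL(2,\co)$-character varieties. Their values therefore generate a number field $K\subset\R$. Since $\alpha$ is irreducible, the $K$-span $\mathcal Q$ of its image is a quaternion algebra over $K$, with $\mathcal Q\otimes_K\R=\mathbb H$; see \cite[Section 3.2]{MR03}. Let $G$ be the algebraic group over $K$ of elements of norm one in $\mathcal Q$. Thus $G(\R)=\SU(2)$, and $\alpha$ takes values in $G(K)$.

Take a base point $y\in Y$ and a finite presentation $\langle g_1,\dots,g_m\mid R_1,R_2,\dots\rangle$ of $\pi_1(W)$. Choose generators $y_j$ of $\pi_1(Y)$ and words $P_j$ which represent their images. On the smooth affine variety $M=G^m$, consider the system of functions
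\[
s(x)=\bigl(R_i(x)-1,\ P_j(x)-\alpha(y_j)\bigr)_{i,j}.
\]
Its zero scheme parametrizes the extensions of $\alpha$ to $\pi_1(W)$. Since the character of $\beta$ is isolated, the extensions which have this character on $\pi_1(Y')$ form an open and closed subscheme $Z$, defined over $K$. The space $Z(\R)$ is \eqref{ZR}.

By Hironaka's principalization theorem \cite{Hi64}, there is a smooth variety $\wt M$ and a projective birational morphism $p\colon\wt M\to M$, both over $K$, with the following properties. The map $p$ is an isomorphism over $M\setminus Z$, and the scheme $p^{-1}(Z)$ is a divisor $D$ whose support has simple normal crossings. As $M(\R)$ is compact, $\wt M(\R)$ is a closed manifold of dimension $3m$. Let $L$ be the real line bundle on it defined by $\mathcal O(D)$.

\begin{thm}\label{formula}
We have
\[
n_W(\alpha,\beta)=\bigl\langle w_1(L)^{3m},[\wt M(\R)]\bigr\rangle .
\]
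\end{thm}

\subsection{Finite-dimensional reduction}
Represent the $g_i$ by embedded loops which meet only at $y$, and join $y$ to infinity by the ray in the end $Y\times\R_{\leq0}$. Holonomy based at infinity defines a smooth map
\[
\hol\colon\B\to M(\R).
\]
It is a submersion, because a connection can be varied near a point of each loop separately. We use it to identify the flat connections in $\B$ with $Z(\R)$. Below, $\|\cdot\|$ is the $L^2_{k-1,\delta}$-norm.

\begin{lem}\label{lower}
For $A$ near $Z(\R)$ in $\B$, we have $|s(\hol A)|\leq C\|F_A\|\leq C'\|F_A^+\|$.
\end{lem}

\begin{proof}
The change in holonomy under a homotopy of loops is bounded by the integral of $|F_A|$ over the homotopy. Apply this to null-homotopies of the $R_i$, to homotopies from $P_j$ to $y_j$, and to the cylinders $y_j\times\R_{\leq0}$. The weighted Sobolev embedding theorem gives the first inequality.

By the Bianchi identity, $d_AF_A=0$ and $d_A^*F_A=2d_A^*F_A^+$. The elliptic estimate for $d_A+d_A^*$ thus bounds $\|F_A\|$ by a multiple of $\|F_A^+\|+\|F_A\|_{L^2_\delta}$. On the ends, $d_A+d_A^*$ is close to a translation-invariant operator, which is invertible for small $\delta$ since $\ad\alpha$ and $\ad\beta$ are acyclic. Hence the last term can be replaced by the $L^2$-norm of $F_A$ on a compact set. Finally, $\|F_A\|_{L^2}=\sqrt2\,\|F_A^+\|_{L^2}$ by \eqref{energy}.
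\end{proof}

The converse is a version of the usual passage from approximate representations to almost flat connections.

\begin{lem}\label{upper}
Let $\rho\in Z(\R)$. For $x\in M(\R)$ near $\rho$, there is $A_x\in\B$ with
\[
\|F_{A_x}\|=O(|s(x)|),\qquad \hol A_x=x+O(|s(x)|),
\]
and $A_x$ tends to the flat connection $\rho$ as $x\to\rho$.
\end{lem}

\begin{proof}
Put $\epsilon=|s(x)|$. Choose a word for each $\gamma\in\pi_1(W)$, the empty one for $\gamma=1$, and let $x(\gamma)$ be its value at $x$. For fixed $\gamma$ and $\gamma'$, we have $x(\gamma\gamma')=x(\gamma)x(\gamma')+O(\epsilon)$. Also $x(g_i)=x_i+O(\epsilon)$.

On the universal cover of $W$, choose a compactly supported smooth function $\phi\geq0$ whose translates sum to $1$ and which equals $1$ at the base point. Define an $\mathbb H$-valued function by
\[
v(z)=\sum_\gamma\phi(\gamma^{-1}z)\,x(\gamma)\rho(\gamma)^{-1}.
\]
The estimates in this paragraph are meant in each $C^l$-norm on each compact set. We have $v\to1$ as $x\to\rho$. Hence $u=v/|v|$ is defined on any given compact set, and
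\[
u(\gamma z)=x(\gamma)\,u(z)\,\rho(\gamma)^{-1}+O(\epsilon).
\]
So the flat connection form $u^{-1}du$ is $\rho$-equivariant up to $O(\epsilon)$. The form
\[
a=\sum_\gamma\rho(\gamma)\,(\gamma^{-1})^*(\phi\,u^{-1}du)\,\rho(\gamma)^{-1}
\]
is exactly equivariant and equals $u^{-1}du+O(\epsilon)$. Adding $a$ to the flat connection $\rho$ gives a connection $A$ on $W$ with curvature $O(\epsilon)$. Since $u=1$ at the base point, its holonomy based at $y$ is $x+O(\epsilon)$.

On a collar of $Y$, a gauge transformation close to $1$ puts $A$ in Coulomb gauge relative to $\alpha$, with the Neumann boundary condition. As $H^1(Y\times[0,1];\ad\alpha)=0$, the $L^2_k$-norm of $A-\alpha$ on the collar is then bounded by a multiple of the $L^2_{k-1}$-norm of $F_A$, which is $O(\epsilon)$. Cut off this difference and extend by $\alpha$ over the end. Do the same at $Y'$, and call the result $A_x$.

Now $\|F_{A_x}\|=O(\epsilon)$, and $\hol A_x=gxg^{-1}+O(\epsilon)$ for some $g\in\SU(2)$ close to $1$. Both $s(x)$ and $s(\hol A_x)$ are $O(\epsilon)$, the latter by Lemma~\ref{lower}. Thus $g\alpha(y_j)g^{-1}=\alpha(y_j)+O(\epsilon)$ for all $j$. Since $\alpha$ is irreducible, $g=1+O(\epsilon)$.
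\end{proof}

Let $\ind\in\KO(Z(\R))$ be the index bundle of the family of operators $d_A^*\oplus d_A^+$.

\begin{prop}\label{reduction}
There are a neighborhood $U$ of $Z(\R)$ in $M(\R)$, a smooth vector bundle $V\to U$ of rank $3m-d$, and a smooth section $\psi$ of $V$ such that
\begin{enumerate}
\item $C^{-1}|s|\leq|\psi|\leq C|s|$ on $U$, and $\psi^{-1}(0)=Z(\R)$;
\item $[TU]-[V]$ restricts to $\ind$ on $Z(\R)$;
\item if $d=0$, then $n_W(\alpha,\beta)$ is the mod $2$ degree of $\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A$ be flat, and let $T'_A\subset T_A\B$ be the kernel of the derivative of $\hol$. We claim that $d_A^+$ is injective on $T'_A$. If $d_A^+a=0$, then integration by parts gives $d_Aa=0$. If in addition $a\in T_A'$, then the periods of $a$ based at infinity vanish, so $a=d_A\xi$ with $\xi$ decaying on the first end. On the other end, $\xi$ tends to a parallel section of $\ad\beta$, which is zero. Hence $a$ is tangent to the gauge orbit, and the claim follows.

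Thus the spaces $d_A^+(T_A')$ form a subbundle of $\mathcal E|_{Z(\R)}$ of corank $3m-d$. Choose a smooth subbundle $V\subset\mathcal E$ near $Z(\R)$ which is complementary to it along $Z(\R)$. The section of $\mathcal E/V$ induced by $F^+$ is transverse to zero near $Z(\R)$. Its zero set $S$ is a manifold with $T_AS\oplus T'_A=T_A\B$ for flat $A$. After shrinking, $\hol$ is therefore a diffeomorphism from $S$ onto a neighborhood $U$ of $Z(\R)$. Identify $S$ with $U$ and put $\psi=F^+|_S$. This is a finite-dimensional reduction of the Fredholm section, so (2) and (3) hold.

The lower bound in (1) is Lemma~\ref{lower}. By compactness, it is enough to prove the upper bound near each point of $Z(\R)$. Take $A_x$ from Lemma~\ref{upper}. By transversality, there is a point $x'\in S$ at distance $O(\|F^+_{A_x}\|)=O(|s(x)|)$ from $A_x$. Then $\psi(x')$ and the distance from $x$ to $x'$ are both $O(|s(x)|)$. Since $\psi$ is smooth, so is locally Lipschitz, $\psi(x)=O(|s(x)|)$.
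\end{proof}

\subsection{The index bundle}
The next lemma is known; compare the height bounds for configuration spaces in \cite{BCLZ16}. We recall the proof.

\begin{lem}\label{height}
Every class $x\in H^*(\Omega^3S^3;\F_2)$ of positive degree satisfies $x^4=0$.
\end{lem}

\begin{proof}
Let $\iota$ be the class of the component of degree one. By \cite{CLM76}, the ring $H_*(\Omega^3S^3;\F_2)$ injects into $H_*(\Omega^\infty S^\infty;\F_2)$, and it is the polynomial algebra over $\F_2[\iota^{\pm1}]$ on the classes $Q_1^aQ_2^b\iota$ with $a+b>0$. Here the $Q_i$ are the Dyer-Lashof operations with lower indices. Let $\mathsf v$ be the dual of the cup square. It is a ring homomorphism with $\mathsf v\iota=\iota$, and the Cartan formula for the coproduct gives $\mathsf vQ_1=0$ and $\mathsf vQ_2=Q_1\mathsf v$. So $\mathsf v$ kills the generators with $a>0$ and sends $Q_2^b\iota$ to $Q_1^b\iota$. Hence $\mathsf v^2=0$ in positive degrees.
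\end{proof}

\begin{prop}\label{SW}
The total Stiefel-Whitney class of $\ind$ is $1$.
\end{prop}

\begin{proof}
Put $B=Z(\R)$, a compact polyhedron. The adjoint bundles form an $\SO(3)$-bundle $E$ over $W\times B$. Since $\alpha$ and $\beta$ have trivial centralizer in $\SO(3)$, its restriction to $\partial W\times B$ is canonically the pull-back of $\ad\alpha\amalg\ad\beta$. Trivializing these two bundles, we obtain a class $[E]\in\KO(W\times B,\partial W\times B)$. By excision for the index of real families \cite{AS71}, $\ind$ differs by a trivial bundle from the slant product of $[E]$ with the class
\[
[d^*\oplus d^+]\in\KO_0(W,\partial W).
\]

Choose a map $W\to S^3\times[0,1]$ which takes $Y$ and $Y'$ to the two ends and is a homology equivalence of pairs. As $B\SO(3)$ is simply connected, $E$ is pulled back from the bundle clutched by some map $g\colon S^3\times B\to\SO(3)$. Write $g(z,b)=g(*,b)\,g_1(z,b)$. The second factor has a unique lift $\wt g_1$ to $\SU(2)$ with $\wt g_1(*,b)=1$, which we view as a map $B\to\Omega^3S^3$. In the decomposition
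\[
\KO(W\times B,\partial W\times B)\cong\KO^{-1}(S^3\times B)\cong\KO^{-1}(B)\oplus\KO^{-4}(B),
\]
the components of $[E]$ are $[g(*,\cdot)]$ and $[g_1]$. The slant product multiplies them by elements of $\KO^1(\mathrm{pt})=0$ and $\KO^4(\mathrm{pt})$, respectively.

Let $\xi\in\KO(B)\cong\mathit{KSp}^{-4}(B)$ be the class of the composite
\[
B\longrightarrow\Omega^3S^3\longrightarrow\Omega^3\mathit{Sp}\simeq\z\times BO;
\]
compare \cite{AJ78}. The standard representation of $\SU(2)$ on $\R^4$ generates $\pi_3(\SO)$, so the adjoint representation is a multiple of it in this group. Hence $[g_1]$ is a multiple of the image of $\xi$ under $\mathit{KSp}^{-4}(B)\to\KO^{-4}(B)$. That map is multiplication by an element of $\KO^{-4}(\mathrm{pt})$. The product $\KO^{-4}(\mathrm{pt})\otimes\KO^4(\mathrm{pt})\to\KO^0(\mathrm{pt})=\z$ has image $4\z$. Therefore $\ind$ is stably equal to $4l\xi$ for some $l\in\z$. Since $w(\xi)$ is pulled back from $\Omega^3S^3$, Lemma~\ref{height} gives $w(\xi)^4=1$.
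\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{formula}]
Put $\nu=3m$, and let $t$ be the canonical section of $L$, which vanishes exactly on $D(\R)$. If $Z(\R)$ is empty, both sides are zero. Suppose that it is not.

Take $U$, $V$ and $\psi$ from Proposition~\ref{reduction}. Since $Z(\R)$ is a compact real algebraic set, we may assume that $U$ deformation retracts onto it. The tangent bundle of $M(\R)=\SU(2)^m$ is trivial, so Proposition~\ref{SW} gives $w(V)=1$.

Put $\wt U=p^{-1}(U)\subset\wt M(\R)$. The irreducible components of $D$ are smooth, so near any real point $t$ is a unit times a monomial in real coordinates. The components of $p^*s$ generate the ideal of $D$ there. Hence $|p^*\psi|$ is locally bounded above and below by positive multiples of $|t|$. By Taylor's theorem, a smooth function bounded by a multiple of a monomial is a smooth multiple of that monomial. It follows that $p^*\psi=j(t)$ for a smooth bundle map $j\colon L\to p^*V$ over $\wt U$. The lower bound shows that $j$ is injective. Thus
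\[
p^*V=L\oplus V',\qquad p^*\psi=(t,0),\qquad w_i(V')=w_1(L)^i\ \text{ for all }i,
\]
where $V'$ has rank $\nu-d-1$.

Let $e\in H^1_c(\wt U;\F_2)$ be the Euler class of $L$ localized by $t$. Its image in $H^1(\wt M(\R);\F_2)$ is $w_1(L)$, so
\begin{equation}\label{local}
\bigl\langle w_1(L)^\nu,[\wt M(\R)]\bigr\rangle=\bigl\langle e\cup w_{\nu-1}(V'),[\wt U]\bigr\rangle .
\end{equation}
If $d=0$, the right-hand side is the mod $2$ degree of $p^*\psi$. The map $p\colon\wt U\to U$ is proper and is a diffeomorphism over a dense open set, so it has mod $2$ degree one. Hence \eqref{local} is the mod $2$ degree of $\psi$, which is $n_W(\alpha,\beta)$.

If $d>0$, then $w_{\nu-1}(V')=0$ for reasons of rank, so \eqref{local} vanishes. If $d<0$, we reverse the orientation of $W$. This does not change $\wt M$ or $L$, and Lemma~\ref{reverse} returns us to the case $d>0$. In both cases $n_W(\alpha,\beta)=0$ by definition.
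\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assertion (1) is immediate from Theorem~\ref{formula}.

For (2), note that $\wt M$ is quasi-projective. Choose a divisor $H$ over $K$ such that $D+2H$ is very ample. By Bertini's theorem, there are $3m$ sections of $\mathcal O(D+2H)$ over $K$ which vanish transversely on a finite reduced $K$-scheme $T$. Let $\tau\colon K\to\R$ be any embedding with $\mathcal Q\otimes_\tau\R\cong\mathbb H$, and indicate base change by a subscript. Then $\wt M_\tau(\R)$ is a closed manifold. Since the square of a real line bundle is trivial, our sections give sections of $L_\tau$. Therefore
\[
\bigl\langle w_1(L_\tau)^{3m},[\wt M_\tau(\R)]\bigr\rangle\equiv\#T_\tau(\R)\equiv\#T_\tau(\co)=\deg T\pmod2,
\]
because the non-real points of $T_\tau$ occur in conjugate pairs. The right-hand side does not depend on $\tau$.

Taking $\tau$ to be the inclusion, we see from Theorem~\ref{formula} that $\deg T$ is odd. Now take $\tau=\sigma|_K$. This embedding is real, since $\alpha^\sigma$ and $\beta^\sigma$ have real characters. Moreover $\mathcal Q\otimes_\tau\R\cong\mathbb H$, since $\alpha^\sigma$ is unitary. Hence $w_1(L_\tau)^{3m}\neq0$. In particular the canonical section of $L_\tau$ has a zero, so $Z_\tau(\R)$ is non-empty. A point of it restricts to an $\SU(2)$-representation of $\pi_1(Y')$ with the same character as $\beta^\sigma$, so $\beta^\sigma$ is unitary. Finally, $\wt M_\tau$ and $L_\tau$ are data of the kind used in Theorem~\ref{formula} for the pair $(\alpha^\sigma,\beta^\sigma)$. That theorem gives $n_W(\alpha^\sigma,\beta^\sigma)=1$.

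The last assertion follows by applying (2) to $\sigma$ and $\sigma^{-1}$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Rigidity of instanton homology}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Let $X$ be a homology cobordism from $Y$ to itself. We first show that $N_X$ is diagonal. In case (a), this holds because its blocks have size one. In case (b), suppose that a representation $\rho$ of $\pi_1(X)$ restricts to $\alpha$ and $\beta$ on the two ends. Choose $\sigma$ such that $\alpha^\sigma$ lifts the holonomy. Stokes' theorem, applied to $\rho^\sigma$ as in \cite{MNT26}, shows that $\beta^\sigma$ has the same signed volume as the holonomy. By the Gromov-Thurston-Goldman rigidity theorem \cite[Theorem 6.1]{Du99} and Mostow rigidity, a representation with this volume is conjugate to the holonomy in $\mathit{PSL}(2,\co)$. Lifts to $\SL(2,\co)$ are unique for a homology sphere, so $\alpha=\beta$.

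One of $r_0(Y)$ and $r_0(-Y)$ is finite, and $N_X$ does not depend on the orientation by Theorem~\ref{main}(1). So Proposition~\ref{leading}(2) shows that some diagonal entry of $N_X$ is $1$. All elements of $R^*(Y)$ are Galois conjugate, so $N_X$ is the identity matrix by Theorem~\ref{main}(2). By Proposition~\ref{leading}(1), $\det f_X$ is odd. Thus $f_X$ is an automorphism of the complex $C_*(Y)\otimes\z_{(2)}$, which proves the first assertion.

For a homology cobordism $W$ from $Y$ to $Y'$, apply this to $X=W\cup_{Y'}-W$. The map induced by $X$ is the composite of those induced by $W$ and $-W$, so the first of these is a split injection.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{casson}]
If $W$ joins two such homology spheres, then both composites of the maps induced by $W$ and $-W$ are automorphisms. Hence $W$ induces a graded isomorphism. By Taubes' theorem \cite{Ta90}, the Euler characteristic of $I_*$ is twice the Casson invariant, up to a universal sign.
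\end{proof}

\subsection{Brieskorn spheres}
Let $\Sigma=\Sigma(a_1,a_2,a_3)$ and $a=a_1a_2a_3$. Choose integers $b_i$ with $\sum b_ia/a_i=1$. Then
\[
\pi_1(\Sigma)=\langle x_1,x_2,x_3,z\mid z\text{ central},\ x_i^{a_i}=z^{-b_i},\ x_1x_2x_3=1\rangle .
\]
We use the following facts from \cite{FS90} and \cite{KK90}. The manifold $\Sigma$ is non-degenerate, and all Floer indices have the same parity. An element $\alpha\in R^*(\Sigma)$ sends $z$ to $(-1)^\eta$ with $\eta\in\{0,1\}$, and it sends $x_i$ to an element of trace $2\cos\theta_i$, where
\[
\theta_i=\pi\ell_i/a_i,\qquad0<\ell_i<a_i,\qquad\ell_i\equiv\eta b_i\pmod2 .
\]
These data determine $\alpha$. They occur exactly when
\begin{equation}\label{triangle}
|\theta_1-\theta_2|<\theta_3<\min\{\theta_1+\theta_2,\ 2\pi-\theta_1-\theta_2\}.
\end{equation}
With $e=\sum\ell_ia/a_i$, we have
\begin{equation}\label{csB}
\cs_{-\Sigma}(\alpha)\equiv\frac{e^2}{4a}\pmod\z .
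\end{equation}

We note three consequences. First, $\cs(\alpha)$ determines $\ell_i^2$ modulo $a_i$ for each $i$. Second, every value of the character of $\alpha$ is an integer polynomial in the numbers $2\cos\theta_i$, so all Galois conjugates of $\alpha$ have real characters. Third, the three fields $\q(e^{\pi\sqrt{-1}/a_i})$ are linearly disjoint, so the three traces can be conjugated independently.

\begin{proof}[Proof of Theorem~\ref{prime} and Corollary~\ref{furuta}]
Let $(a_1,a_2,a_3)=(2,q,r)$. Then $\ell_1=1$, which forces $\eta=1$. So the parities of $\ell_2$ and $\ell_3$ are fixed. Since $q$ is an odd prime, $\ell_2$ is determined by its parity and its square modulo $q$, and likewise for $\ell_3$. Hence the Chern-Simons values are distinct.

As $\ell$ runs over the integers of a fixed parity with $0<\ell<q$, the numbers $2\cos(\pi\ell/q)$ run over the conjugates of one of $\pm2\cos(2\pi/q)$. The same holds for $r$. So the elements of $R^*(\Sigma)$ are Galois conjugate, and Theorem~\ref{rigid}(a) applies. The map is injective over $\z$ because $I_*(\Sigma;\z)$ is free.

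The corollary follows, since $R(2,3,6n-1)=1$ and $I_*(\Sigma(2,3,6n-1))$ has rank $2n$ \cite{FS90}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{allB}]
The rank of $I_*$ does not depend on the orientation, so we work with $Y=-\Sigma$. Then $r_0(Y)=1/4a$ by \cite[Corollary 1.4]{NST24}. Let $W$ be a homology cobordism from $Y$ to $Y'$, and put $X=W\cup_{Y'}-W$.

Form a graph on $R^*(Y)$ by joining $\alpha$ and $\beta$ whenever $n_X(\alpha,\beta)$ or $n_X(\beta,\alpha)$ is non-zero. Then $N_X$ is the direct sum of its restrictions to the components, and $\cs$ is constant on each component. By Proposition~\ref{leading}(2), there is a component $\mathcal C$ with $\cs\equiv1/4a$ on which $N_X$ has the eigenvalue $1$. Fix $\alpha\in\mathcal C$.

Suppose that $\alpha^\sigma$ is unitary. All conjugate characters are real, so we can apply Theorem~\ref{main}(2) along the edges of $\mathcal C$, and then do the same with $\sigma^{-1}$. This shows that $\sigma$ maps $\mathcal C$ bijectively onto the component of $\alpha^\sigma$ and preserves the entries of $N_X$. By Corollary~\ref{rank}, $\rank I_*(Y')$ is therefore at least the number of distinct Chern-Simons values of unitary conjugates of $\alpha$.

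It remains to estimate this number. Let $\varphi$ be Euler's function, and let $\omega(a)$ be the number of primes dividing $a$. By \eqref{csB}, each $\ell_i$ is prime to $a_i$. Let $S_i$ be the set of $\theta\in(0,\pi)$ for which $2\cos\theta$ is conjugate to $2\cos\theta_i$. Then $|S_i|\geq\varphi(a_i)/2$. Every triple in $S_1\times S_2\times S_3$ comes from a conjugate of $\alpha$, and that conjugate is unitary if the triple satisfies \eqref{triangle}.

The product of the numbers $4\sin^2\theta$ over $\theta\in S_i$ is a positive integer, and each factor is at most $4$. Hence at least half of the elements of $S_i$ satisfy $\sin\theta\geq1/4$. For two such elements of $S_1$ and $S_2$, the interval allowed for the third angle by \eqref{triangle} has length at least $1/2$. We may assume that $a_3$ is the largest of the $a_i$, so that $a_3\to\infty$ as $a\to\infty$. The primitive roots of unity of large order are equidistributed on the circle. So for large $a$, every subinterval of $(0,\pi)$ of length $1/2$ contains at least one seventh of $S_3$. Thus $\alpha$ has at least $\varphi(a)/224$ unitary conjugates.

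A unit modulo $a$ has at most $2^{\omega(a)+1}$ square roots, so at most that many of these conjugates share a Chern-Simons value. We conclude that
\[
\rank I_*(Y')\geq\frac{\varphi(a)}{448\cdot2^{\omega(a)}}
\]
for large $a$. The right-hand side exceeds $a^{1-\varepsilon}$ once $a$ is large enough.
\end{proof}

\subsection{A hyperbolic $3$-manifold}

\begin{proof}[Proof of Proposition~\ref{hyp}]
Let $Y=S^3_{1/2}(5_2^*)$. By \cite[Section 7]{NST24}, $R^*(Y)$ consists of eight non-degenerate elements $\rho_1,\dots,\rho_8$, and $|\lambda(Y)|=4$. So all Floer indices have the same parity. By the table of Chern-Simons values given there, each of $\rho_1,\rho_4,\rho_6,\rho_7$ is the only element of $R^*(Y)$ with its value, and the value of $\rho_1$ is $r_0(Y)$. By \cite[Section 4]{MNT26}, these four representations are Galois conjugate.

For any homology cobordism $X$ from $Y$ to itself, Proposition~\ref{leading}(2) gives $n_X(\rho_1,\rho_1)=1$. By Theorem~\ref{main}, $N_X$ then has four blocks equal to $(1)$. The result follows from Corollary~\ref{rank}.
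\end{proof}

\end{document}
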